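\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\Sol}{\mathcal S}
\newcommand{\Pol}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Analytic Bounded Solutions of Almost Every Equation\\ with Several State-Dependent Delays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns the system
$$
\dot x(t)=f\big(x(t),x(t-r_1(x(t))),\ldots,x(t-r_M(x(t)))\big),
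$$
in which $f$ and the delays $r_k$ are analytic. When the delays are constant, every solution that is bounded in the past is analytic. We determine which such solutions are analytic for almost every equation with $M\ge2$ state-dependent delays, where ``almost every'' refers both to prevalence and to Baire category. They are exactly the solutions that tend to an equilibrium as $t\to-\infty$. Every other bounded solution, whether periodic, quasiperiodic or chaotic, has a point of nonanalyticity in each delay interval. No hyperbolicity is assumed. For $M=1$ and almost every equation, a recurrent solution can be analytic only if a change of time makes its delay constant. For almost every scalar equation with one increasing and one decreasing delay, each bounded solution is analytic either everywhere or nowhere. These results follow from a bound on the radius of analyticity in terms of the compositions of the maps $t\mapsto t-r_k(x(t))$.
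\end{abstract}

\section{Introduction}

Our subject is the autonomous system
\begin{equation}\label{eq}
\dot x(t)=f\big(x(t),x(\eta_1(t)),\ldots,x(\eta_M(t))\big),\qquad \eta_k(t)=t-r_k(x(t)),
\end{equation}
where $x(t)\in\R^N$ and the functions $f,r_1,\ldots,r_M$ are analytic. By a {\bf bounded solution} we mean a solution on an interval $(-\infty,t_+)$, with $t_+\le\infty$, which is bounded and satisfies $\inf_t r_k(x(t))>0$ for each $k$. If the delays are positive, this includes every periodic solution and every solution on a compact attractor. Bounded solutions are $C^\infty$. We ask which of them are analytic.

For constant delays all of them are, by a theorem of Nussbaum~\cite{nuss}. Krisztin~\cite{kr} obtained the same conclusion for delays defined by a threshold condition, such as
\begin{equation}\label{thr}
\int_{t-r}^t a(x(s))\,ds=\mbox{constant}
\end{equation}
with $a$ positive and analytic. Mallet-Paret and Nussbaum~\cite{mn} observed that a delay of the form \eqref{thr} becomes constant after a change of time. They also discovered that analyticity can fail when a variable time-shift $\eta(t)$ is prescribed. Solutions are analytic at contractive periodic points of $\eta$, whereas at an expansive fixed point of a scalar linear equation analyticity requires a certain number $w_\infty$ to vanish. For a class of integral equations they proved that $w_\infty\ne0$, and in~\cite{mn2} they studied the fine structure of the set of nonanalyticity. They name state-dependent delays as a motivation for their work. In~\cite[Section~6]{mn} they leave that case open, together with several delays, nonlinear systems at expansive points, quasiperiodic systems, solutions on unstable manifolds, and the question whether nonanalyticity is generic.

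For state-dependent delays the later results known to us go in the positive direction. He and de la Llave~\cite{hl} constructed analytic quasiperiodic solutions of quasiperiodically forced equations, for a set of parameters of positive measure. The preprint of Hu~\cite{hu} asserts the analyticity of bounded solutions for one delay, under a hypothesis that keeps $\dot\eta$ between positive constants; see the remark at the end of Section~5. Equations with two state-dependent delays have periodic orbits and invariant tori that have been studied numerically in~\cite{chk}. The existence of some of these periodic orbits was recently proved in~\cite{berg}, by an argument carried out in $C^1$.

We answer the question for {\bf typical} equations. This means all equations outside a subset of the space of analytic pairs $(f,r)$ which is both meager and Haar null. The exceptional set does not depend on the solution. Our main result, Theorem~\ref{main}, is the following.
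\begin{quote}
{\it For a typical equation \eqref{eq} with $M\ge2$, a bounded solution is analytic if and only if it converges to an equilibrium as $t\to-\infty$. Any other bounded solution has a point of nonanalyticity in every interval $[\eta_k(t),t]$.}
\end{quote}
In particular such an equation has no nonconstant periodic, quasiperiodic or recurrent solution that is analytic. For a typical equation with $M=1$, we show that a nonconstant recurrent solution can be analytic only if its delay satisfies a threshold condition along that solution (Theorem~\ref{one}). Thus a reduction to constant delay, which explains Krisztin's example, is also necessary. These theorems do not decide analyticity for an individual equation given in advance.

Three steps lead to these results. The first is a way to prove that a property holds for all bounded solutions of almost every equation. Such solutions need not persist under perturbation, so one cannot follow them and differentiate with respect to the equation. We count instead. The set of bounded solutions has finite dimension, as in Mallet-Paret~\cite{mp76}, and we play this against an $n$-dimensional family of perturbations with frequencies of order $n$. Comparing a dimension with a number of parameters is familiar from embedding theorems~\cite{syc}. Here the set of solutions moves with the parameters, and the comparison has to be repeated on about $n/\log n$ scales. The second step uses this method to show that if $x$ is analytic at $t$, then
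$$
S(t)=\sup\Big|\frac{d}{dt}\,x\big(\eta_{k_m}\circ\cdots\circ\eta_{k_1}(t)\big)\Big|
$$
is finite, the supremum being over all finite compositions. The third step is the observation that each delay, measured in the new time $\int S\,dt$, is a monotone function of $t$. The delays therefore become constant in the distant past, so the time-shifts commute in the limit. For a typical equation this can happen only at an equilibrium.

Section~2 introduces the compositions of the time-shifts and gives sufficient conditions for analyticity. Section~3 contains the counting argument (Theorem~\ref{crit}). In Section~4 it yields a general position theorem and the bound on $S$ (Theorems~\ref{gp} and~\ref{radius}). The main results are proved in Section~5. In Section~6 we show that solutions are typically nowhere analytic when two delays vary in opposite directions (Theorem~\ref{nowhere}), and near a Hopf bifurcation (Theorem~\ref{hopf}). Section~7 lists some questions that remain.

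\section{Compositions of the Time-Shifts: Analyticity}

Fix integers $N,M\ge1$ and a real number $\rho>0$, and let $|\cdot|$ denote the maximum norm. Let $\X$ be the space of pairs $F=(f,r)$ of maps
$$
f:\R^{N(M+1)}\to\R^N,\qquad r=(r_1,\ldots,r_M):\R^N\to\R^M,
$$
which extend holomorphically to the tubes $|\im z|<\rho$. With locally uniform convergence on the tubes, $\X$ is a separable Fr\'echet space. We refer to its elements as equations. The argument of $f$ is written $U=(u_0,\ldots,u_M)$, and $B_k=D_{u_k}f$. For $u\in\R^N$ and $\omega\in\R$ put
$$
H(u,\omega)=\ii\omega I-B_0(u,\ldots,u)-\sum_{k=1}^Me^{-\ii\omega r_k(u)}B_k(u,\ldots,u).
$$
An equilibrium is a point $x_*$ with $f(x_*,\ldots,x_*)=0$. It is hyperbolic if $H(x_*,\omega)$ is invertible for all real $\omega$. Taking $\omega=0$ shows that a hyperbolic equilibrium is isolated.

Let $x$ be a bounded solution. A {\bf word} $w$ is a finite, possibly empty, string of letters from $\{1,\ldots,M\}$, and $|w|$ is its length. Define
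$$
\eta_\emptyset(t)=t,\qquad \eta_{wk}=\eta_k\circ\eta_w,\qquad y_w=x\circ\eta_w,\qquad Y_w=(y_w,y_{w1},\ldots,y_{wM}).
$$
Then $\dot x\circ\eta_w=f(Y_w)$, and the chain rule gives
\begin{equation}\label{chain}
\dot y_w=\dot\eta_w\,f(Y_w),\qquad
\dot\eta_w=\prod_{vk\preceq w}\big(1-Dr_k(y_v)f(Y_v)\big),
\end{equation}
where the product is over the nonempty initial segments $vk$ of $w$. The function
$$
S(t)=\sup_w|\dot y_w(t)|\in[0,\infty]
$$
is lower semicontinuous. Since $y_{wv}=y_v\circ\eta_w$, it satisfies
\begin{equation}\label{super}
S(t)\ge|\dot x(t)|,\qquad S(t)\ge|\dot\eta_w(t)|\,S(\eta_w(t)),
\end{equation}
with the convention $0\cdot\infty=0$.

We write $\alpha(x)$ for the set of locally uniform limits $\hat x=\lim x(\cdot+t_n)$ with $t_n\to-\infty$. As $x$ is Lipschitz, every such sequence of translates has a convergent subsequence, and each limit is a bounded solution on $\R$. Objects attached to $\hat x$ carry a hat. By \eqref{chain}, the translates of $y_w$, $\dot y_w$ and $\dot\eta_w$ converge locally uniformly to the corresponding functions for $\hat x$. Hence
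\begin{equation}\label{lsc}
\hat S(t)\le\liminf_{n\to\infty}S(t+t_n).
\end{equation}
A bounded solution on $\R$ is {\bf recurrent} if $x\in\alpha(x)$.

The two results of this section hold for every equation. The first is a unique continuation property.

\begin{lemma}\label{uc}
Let $x$ be a nonconstant bounded solution. For every $t$ there is a word $w$ with $\dot\eta_w(t)=1$ and $\dot x(\eta_w(t))\ne0$. In particular $S(t)>0$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of $t$ such that $\dot x(\eta_w(t))=0$ for all $w$. It is closed in $(-\infty,t_+)$, and we show that it is open. Let $t_0\in Z$ and $t_w=\eta_w(t_0)\le t_0$, and for small $|s|$ put
$$
g(s)=\sup_w|x(t_w+s)-x(t_w)|.
$$
Then $|\eta_k(t_w+s)-t_{wk}-s|\le Cg(s)$. Since $x$ is Lipschitz, it follows that
$|x(\eta_k(t_w+s))-x(t_{wk})|\le Cg(s)$, with a larger constant $C$ that is independent of $w$. As $\dot x(t_w)=0$, equation \eqref{eq} gives $|\dot x(t_w+s)|\le Cg(s)$. Thus $g(s)\le C|\int_0^sg|$, and $g=0$ by Gronwall's inequality. So $x$ is constant on an interval of fixed radius about each $t_w$, and $\eta_w(t_0+s)=t_w+s$ there. This proves that $Z$ is open.

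Since $x$ is nonconstant, $Z$ is empty. Given $t$, take a shortest word $w$ with $\dot x(\eta_w(t))\ne0$. Every factor of $\dot\eta_w(t)$ in \eqref{chain} then equals $1$.
\end{proof}

The next proof uses the device of~\cite{nuss}, which is to regard all the shifted copies of $x$ as a single solution of an ordinary differential equation in a sequence space. Part~(2) is a state-dependent counterpart of~\cite[Theorem~2.1]{mn}.

\begin{theorem}\label{suff}
Let $x$ be a bounded solution.
\begin{itemize}
\item[(1)] If $x(t)$ tends to a hyperbolic equilibrium $x_*$ as $t\to-\infty$, then $x$ is analytic on $(-\infty,t_+)$.
\item[(2)] If $J\subseteq(-\infty,t_+)$ is open, and if $\eta_k(J)\subseteq J$ and $\sup_J|\dot\eta_k|<1$ for every $k$, then $x$ is analytic on $J$.
\end{itemize}
\end{theorem}

\begin{proof}
We first show that the convergence in (1) is exponential. Let
$$
\Lambda\xi=\dot\xi-B_0\xi-\sum_{k=1}^MB_k\,\xi(\cdot-r_k(x_*)),
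$$
with the matrices evaluated at $(x_*,\ldots,x_*)$. By hyperbolicity there is a Green's function $G$, with $|G(t)|\le Ce^{-2\gamma|t|}$ for some $\gamma>0$, such that $\xi=G*\Lambda\xi$ whenever $\xi$ and $\dot\xi$ are bounded on $\R$; see~\cite[Section~4]{mp99}. Let $\xi$ be a smooth function on $\R$ which equals $x-x_*$ near $-\infty$ and vanishes near $+\infty$, and let $L$ bound the delays along $x$. Since $\xi$ and $\dot\xi$ tend to zero at $-\infty$, for each $\eps>0$ we have $|\Lambda\xi(t)|\le\eps\max_{[t-L,t]}|\xi|$ outside a compact set. The finite norms $\|\xi\|_n=\sup_t\min\{e^{\gamma|t|},n\}|\xi(t)|$ therefore satisfy
$$
\|\xi\|_n\le C\eps\|\xi\|_n+C_\eps,
$$
where neither constant depends on $n$, and $C$ does not depend on $\eps$. Taking $C\eps<1$ and letting $n\to\infty$ gives $|x(t)-x_*|=O(e^{\gamma t})$. The delays have a positive lower bound. So for any $t_0<t_+$ there is $\theta\in(0,1)$ with
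\begin{equation}\label{decay}
|y_w(t)-x_*|\le C\theta^{|w|}\qquad\mbox{for all $w$ and all $t$ near $t_0$.}
\end{equation}

In case (2) take $t_0\in J$ and $\theta=1$. In both cases let $\mathcal Y$ be the Banach space of families $z=(z_w)$ of vectors in $\C^N$, with norm $\sup_w\theta^{-|w|}|z_w|$. Define $V_w(z)$ to be the formula for $\dot y_w$ in \eqref{chain}, with each $y_v$ replaced by $y_v(t_0)+z_v$. We claim that $|V_w(z)|\le C\theta^{|w|}$ on a small ball about $0$ in $\mathcal Y$. In case (1), \eqref{decay} gives $|f(Y_v)|\le C\theta^{|v|}$ at these complex arguments, so the products in \eqref{chain} are uniformly bounded and the claim follows. In case (2), $f$ is bounded there and every factor has modulus at most $1$ if the ball is small.

Thus $V=(V_w)$ is a bounded map of the ball into $\mathcal Y$ with holomorphic coordinates, and Cauchy's estimates show that it is holomorphic. The same bounds show that $z(t)=(y_w(t)-y_w(t_0))$ is a Lipschitz curve in $\mathcal Y$ near $t_0$. It satisfies $z(t)=\int_{t_0}^tV(z(s))\,ds$, so it is the unique local solution of a holomorphic differential equation in $\mathcal Y$. Hence it is analytic, and so is $x=y_\emptyset$.
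\end{proof}

\section{Negligible Sets of Equations}

A Borel set $E\subseteq\X$ is {\bf Haar null}, or shy, if there is a compactly supported probability measure $\mu$ on $\X$ with $\mu(E-F)=0$ for every $F\in\X$. Haar null sets have empty interior, and a countable union of them is Haar null~\cite{chr,hsy}. We call a set {\bf negligible} if it lies in a countable union of closed Haar null sets. A statement holds for a {\bf typical} equation if it holds outside a negligible set. It then holds on a set that is both prevalent and residual.

\begin{lemma}\label{hyp}
All equilibria of a typical equation are hyperbolic.
\end{lemma}

\begin{proof}
For each integer $L$, the set of equations with an equilibrium $|u|\le L$ such that $\det H(u,\omega)=0$ for some $|\omega|\le L$ is closed. So it is enough to show that for each $(f,r)$, and for Lebesgue almost every $(a,\beta)\in\R^N\times\R$, the equation $(f+a+\beta u_0,r)$ has only hyperbolic equilibria.

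The point $u$ is a nonhyperbolic equilibrium of this equation exactly when $a=-f(u,\ldots,u)-\beta u$ and $\beta$ is an eigenvalue of $H(u,\omega)$ for some real $\omega$. Fix $u$. A real eigenvalue of $H(u,\omega)$ is also an eigenvalue of the complex conjugate matrix. The resultant of the two characteristic polynomials is analytic in $\omega$. It is nonzero for large $|\omega|$, because $H(u,\omega)-\ii\omega I$ is bounded. Hence only finitely many $\omega$, and finitely many $\beta$, can occur. By Fubini's theorem the pairs $(u,\beta)$ that occur form a null set in $\R^{N+1}$. Its image under the smooth map $(u,\beta)\mapsto(a,\beta)$ is also null.
\end{proof}

For an integer $L\ge1$, let $\Sol_L$ be the set of pairs $(F,x)$ such that $x$ solves the equation $F$ on $(-\infty,0]$, with $|x|\le L$ and $0\le r_k(x)\le L$ for all $k$. We use locally uniform convergence for $x$. By the Ascoli--Arzel\`a theorem, the projection $\pi:\Sol_L\to\X$ takes closed sets to closed sets.

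The following lemma is a version of the covering argument of~\cite{mp76}, in which the equation is allowed to vary by an amount comparable to the scale.

\begin{lemma}\label{cover}
Let $\K\subseteq\X$ be compact and let $T\ge L$. There is $d>0$ with the following property. Let $0<R\le\frac12$, and consider a collection of pairs $(F,x)\in\Sol_L$ with $F\in\K$, any two of whose equations differ by at most $R$ at real points. Then the collection can be divided into at most $R^{-d}$ classes, so that any two solutions in one class differ by at most $R$ on $[-T,0]$.
\end{lemma}

\begin{proof}
The solutions have a common Lipschitz constant. So the difference $\Delta$ of two of them satisfies $|\dot\Delta(t)|\le C(R+\max_{[t-L,t]}|\Delta|)$. With $J_m=[-(m+1)T,-mT]$, Gronwall's inequality gives
$$
\|\Delta\|_{C^1(J_{m-1})}\le C_1\big(R+\|\Delta\|_{C(J_m)}\big)\qquad(m\ge1),
$$
where $C_1$ depends only on $\K$, $L$ and $T$. The ball of radius $2C_1$ in $C^1[0,T]$ can be covered by a finite number $Q$ of sets of diameter at most $\frac12$ in $C[0,T]$. Therefore a class of diameter at most $s$ on $J_m$, where $s\ge R$, splits into at most $Q$ classes of diameter at most $s/2$ on $J_{m-1}$. Start with the whole collection, $s=2L$ and $m=\lceil\log_2(2L/R)\rceil$. After $m$ steps there are at most $Q^m\le R^{-d}$ classes, for a suitable $d$, and each has diameter at most $R$ on $J_0$.
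\end{proof}

We now describe the perturbations. Regard $F$ as a map with components $F_1,\ldots,F_{N+M}$ depending on the scalar variables $U_1,\ldots,U_{N(M+1)}$. The last $M$ components depend only on $u_0=(U_1,\ldots,U_N)$. A {\bf probe} consists of a component index $j$, a variable index $i$ (with $i\le N$ if $j>N$), an integer $q\ge1$, a rational point $b\in\R^N$ and a rational number $\beta>0$. There are countably many probes.

Given a probe, choose a smooth $\chi:\R^N\to[0,1]$ which equals $1$ for $|u-b|\le2\beta$ and $0$ for $|u-b|\ge3\beta$. Let $\chi_n$ be its convolution with the Gaussian $(\sqrt n/\pi)^{N/2}\exp(-\sqrt n\,u\cdot u)$. Then $\chi_n$ is entire, and $|\chi_n|\le\exp(N\rho^2\sqrt n)$ on the tube. On $\R^N$ we have $0\le\chi_n\le1$, and each derivative of $\chi_n$ is bounded uniformly in $n$. For some $c>0$ and each multi-index $\gamma$, we have at real points
\begin{equation}\label{cut}
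\begin{aligned}
\partial^\gamma(\chi_n-1)&=O(e^{-c\sqrt n})&&\mbox{for }|u-b|\le\beta,\\
\partial^\gamma\chi_n&=O(e^{-c\sqrt n})&&\mbox{for }|u-b|\ge4\beta.
\end{aligned}
\end{equation}

Let $\Pol_n$ be the $n$-dimensional real space spanned by the functions $\cos(mqs)$ of $s$, for $n\le m<2n$, with the supremum norm $\|\cdot\|$ on $\R$. All frequencies lie between $qn$ and $2qn$. So the inequalities of Bohr~\cite{bohr} and Bernstein give, for $P\in\Pol_n$ and $\nu\ge0$,
\begin{equation}\label{bb}
\frac2\pi\,qn\,\|P^{(\nu)}\|\le\|P^{(\nu+1)}\|\le2qn\,\|P^{(\nu)}\|,\qquad |P(z)|\le e^{2qn|\im z|}\|P\|.
\end{equation}
Let $G_nP\in\X$ have $j$th component $\chi_n(u_0)P(U_i)$ and all other components zero. For large $n$,
\begin{equation}\label{size}
|G_nP|\le\|P\|\ \mbox{ at real points},\qquad |G_nP|\le e^{3\rho qn}\|P\|\ \mbox{ on the tube}.
\end{equation}
Put $a_n=e^{-4\rho qn}$ and $\eps_n=e^{-5\rho qn}$. We shall compare pairs $(F,x)$ and $(\wt F,\wt x)$ in $\Sol_L$ which, for some $P\in\Pol_n$ and some number $R$, satisfy
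\begin{equation}\label{close}
\begin{gathered}
F,\wt F\in\K,\qquad \wt F=F+G_nP,\qquad \eps_n\le R\le2a_n,\\
\|P\|\le R,\qquad |\wt x-x|\le R\ \mbox{ on }[-T,0].
\end{gathered}
\end{equation}

The next theorem says that a property of solutions is exceptional if, for solutions with that property, the solution determines the perturbation with slightly better accuracy than one starts with.

\begin{theorem}\label{crit}
Fix a probe, a number $T\ge L$ and a closed set $\B\subseteq\Sol_L$. Assume that for each compact $\K\subseteq\X$ the following holds for all sufficiently large $n$: whenever two pairs in $\B$ satisfy \eqref{close}, we have
\begin{equation}\label{gain}
\|P\|\le R/\sqrt n.
\end{equation}
Then $\pi(\B)$ is closed and Haar null.
\end{theorem}

\begin{proof}
We have already seen that $\pi(\B)$ is closed. Choose $n_0$ so that \eqref{size} holds for $n\ge n_0$. For these $n$, let $P_n$ be independent and uniformly distributed in the balls $\{\|P\|\le a_n\}$ of $\Pol_n$. The series $\sum G_nP_n$ converges uniformly on the tube and uniformly in the choice of the $P_n$. Its possible sums form a compact set, being a continuous image of the product of the balls. Let $\mu$ be the distribution of the sum. Fix $F_0\in\X$, and let $\K$ be the translate of that compact set by $F_0$.

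Take $n$ large, and fix all terms of the series except the $n$th. Let $F_1$ be the sum of $F_0$ and the fixed terms, and put
$$
\Omega=\{P\in\Pol_n:\ \|P\|\le a_n,\ F_1+G_nP\in\pi(\B)\}.
$$
For each $P\in\Omega$ choose $x_P$ with $(F_1+G_nP,x_P)\in\B$. No regularity of this choice is needed.

Suppose that $\Omega'\subseteq\Omega$ has diameter at most $R$, where $\eps_n\le R\le2a_n$. By Lemma~\ref{cover}, it splits into at most $\eps_n^{-d}$ classes, within each of which the solutions $x_P$ differ by at most $R$ on $[-T,0]$. Apply \eqref{gain} to the difference of two elements of a class. We find that each class has diameter at most $R/\sqrt n$ in $\Pol_n$.

Begin with $\Omega'=\Omega$ and $R=2a_n$, and repeat until $R<\eps_n$. The number $m$ of rounds satisfies
$$
m\le1+\frac{2\log(2a_n/\eps_n)}{\log n}=O\Big(\frac n{\log n}\Big).
$$
So $\Omega$ is covered by at most $\eps_n^{-dm}$ balls of radius $\eps_n$. As $\dim\Pol_n=n$, the probability that $P_n\in\Omega$ is at most
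$$
\eps_n^{-dm}\Big(\frac{\eps_n}{a_n}\Big)^n=\exp\Big(O\Big(\frac{n^2}{\log n}\Big)-\rho qn^2\Big).
$$
This bound does not depend on the fixed terms, so by Fubini's theorem it also bounds $\mu(\pi(\B)-F_0)$. It tends to zero as $n\to\infty$.
\end{proof}

To verify \eqref{gain} we need to know how local quantities respond to the perturbation. A {\bf jet polynomial} is a polynomial $\Phi$, with integer coefficients, in the symbols $\partial^\gamma F_l(Y_v)$. Symbols with different $(\gamma,l,v)$ are treated as independent variables. The {\bf order} of $\Phi$ is the largest $|\gamma|$ that occurs. A word $v$ is {\bf active} in $\Phi$ if it occurs in a symbol with $|\gamma|\ge1$. Along a solution, $\Phi$ becomes a function $\Phi(t)$, which depends continuously on $(F,x)\in\Sol_L$. By \eqref{chain}, $\dot\eta_w$ and the components of $\dot y_w$ are jet polynomials of order at most one, whose active words are the proper initial segments of $w$. By the chain rule and \eqref{chain}, the time derivative of a jet polynomial is again one.

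We say that a probe {\bf isolates} a word $w$ in $\Phi$ at time $t$ if $|y_w(t)-b|\le\beta$, while $|y_v(t)-b|\ge4\beta$ for every active word $v\ne w$.

\begin{lemma}\label{resp}
Fix $L$, a probe, a jet polynomial $\Phi$ of order $p$, and $T_0>0$. Let $T\ge T_0+(|v|+1)L$ for all words $v$ occurring in $\Phi$. If two pairs in $\Sol_L$ satisfy \eqref{close}, then the values of $\Phi$ along them satisfy
\begin{equation}\label{crude}
\wt\Phi(t)-\Phi(t)=O(n^pR)\qquad\mbox{for }t\in[-T_0,0].
\end{equation}
If, for the solution $x$, the probe isolates $w$ in $\Phi$ at such a time $t$, then
\begin{equation}\label{fine}
\wt\Phi(t)-\Phi(t)=\sum_{\nu=1}^p\frac{\partial\Phi}{\partial\zeta_\nu}(t)\,P^{(\nu)}(\psi(t))+O(R),
\end{equation}
where $\zeta_\nu$ is the symbol $\partial_i^\nu F_j(Y_w)$ and $\psi=(Y_w)_i$. The implied constants depend only on the fixed data and on $\K$.
\end{lemma}

\begin{proof}
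We have $\eta_{vk}=\eta_v-r_k(y_v)$ and
$$
|\wt y_v-y_v|\le|\wt x(\wt\eta_v)-x(\wt\eta_v)|+|x(\wt\eta_v)-x(\eta_v)|.
$$
Since $x$ is Lipschitz, induction on the length gives $\wt\eta_v-\eta_v=O(R)$ and $\wt Y_v-Y_v=O(R)$ for the words in $\Phi$. Each derivative of $\wt F\in\K$ is uniformly bounded on bounded real sets. Hence
$$
\partial^\gamma\wt F(\wt Y_v)-\partial^\gamma F(Y_v)=\partial^\gamma(G_nP)(Y_v)+O(R).
$$
By \eqref{bb} this is $O(n^{|\gamma|}R)$, which proves \eqref{crude}.

Now expand $\Phi$ to first order in its variables. The remainder is $O(n^{2p}R^2)=O(R)$, because $R\le2a_n$. The symbols with $\gamma=0$ change by $O(R)$. If the probe isolates $w$, then by \eqref{cut} the symbol $\zeta_\nu$ changes by $P^{(\nu)}(\psi)+O(R)$, and every other symbol changes by $O(R)$. This proves \eqref{fine}.
\end{proof}

\section{General Position and the Radius of Analyticity}

The first application of Theorem~\ref{crit} excludes accidental identities along solutions.

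\begin{lemma}\label{noid}
A typical equation has the following property. Let $x$ be a bounded solution, let $\Phi$ be a jet polynomial of order one, and put $\zeta=\partial_iF_j(Y_w)$ and $\psi=(Y_w)_i$. Suppose that at some time $t_0$
$$
\frac{\partial\Phi}{\partial\zeta}\ne0,\qquad \dot\psi\ne0,\qquad y_v\ne y_w\ \mbox{ for every active word }v\ne w.
$$
Then $\Phi(t)$ does not vanish identically near $t_0$.
\end{lemma}

\begin{proof}
Suppose that the property fails for $F$, and translate time so that $t_0=0$. Then there are an integer $L$, a rational $h>0$ and a probe with indices $i,j$ and $q\ge2\pi L/h$, such that $(F,x)\in\Sol_L$ and, throughout $[-h,0]$,
$$
\Phi=0,\qquad\Big|\frac{\partial\Phi}{\partial\zeta}\Big|\ge\frac1L,\qquad|\dot\psi|\ge\frac1L,\qquad\mbox{the probe isolates $w$ in $\Phi$}.
$$
These conditions define a closed set $\B\subseteq\Sol_L$. There are countably many choices of the data, so it suffices to verify \eqref{gain} for each such $\B$.

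Take $T$ as in Lemma~\ref{resp}, with $T_0=h$. For two pairs in $\B$ that satisfy \eqref{close}, formula \eqref{fine} gives $P'(\psi(t))=O(R)$ on $[-h,0]$. The range of $\psi$ on this interval has length at least $h/L\ge2\pi/q$, so it covers a period of $P$. Thus $\|P'\|=O(R)$, and $\|P\|=O(R/n)$ by \eqref{bb}.
\end{proof}

Define matrices $\Gamma_w$, whose entries are jet polynomials, by
$$
\Gamma_\emptyset=I,\qquad\Gamma_{wk}=\dot\eta_{wk}\,\Gamma_wB_k(Y_w).
$$
They have order at most one, and $\Gamma_w$ involves only proper initial segments of $w$. They transmit the effect of $f$ at the time $\eta_w(t)$ to the derivatives of $x$ at the time $t$. Indeed,
\begin{equation}\label{deriv}
x^{(m+1)}=\sum_{|w|=m}\Gamma_wf(Y_w)+\Theta_m,
\end{equation}
where the components of $\Theta_m$ are jet polynomials involving only words of length less than $m$. For $m=0$ this is \eqref{eq}. The inductive step follows from
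$$
\frac d{dt}f(Y_w)=B_0(Y_w)\dot y_w+\sum_{k=1}^M\dot\eta_{wk}B_k(Y_w)f(Y_{wk}),
$$
since differentiation lengthens the words in a jet polynomial by at most one letter.

\begin{theorem}\label{gp}
For a typical equation, every nonconstant bounded solution has the following property. For each $m\ge0$ there is an open dense set of times at which the points $y_w$ with $|w|\le m$ are distinct, and $\dot y_w\ne0$ and $\Gamma_w\ne0$ for all these words.
\end{theorem}

\begin{proof}
We use only the property in Lemma~\ref{noid}. For each $m$ there are finitely many conditions and each is open. So it suffices to show that none of them fails throughout an open interval.

{\it Step 1: $\dot x\ne0$ on a dense set.} Suppose that $x$ is constant on an open interval $J$. Let $\Phi$ be the first component of $\ddot x=Df(Y_\emptyset)\dot Y_\emptyset$. It vanishes on $J$, and its only active word is $\emptyset$. For $\zeta=\partial_if_1(Y_\emptyset)$ we have $\partial\Phi/\partial\zeta=(\dot Y_\emptyset)_i$. Lemma~\ref{noid} therefore forces $\dot Y_\emptyset=0$ on $J$. Each $\eta_k$ is a translation on $J$, so $x$ is constant on the open interval $\eta_k(J)$. By induction, $\dot x(\eta_w(t))=0$ for all $t\in J$ and all $w$. This contradicts Lemma~\ref{uc}.

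{\it Step 2: $\dot y_w\ne0$ on a dense set.} Take $\Phi=\dot\eta_k$ and $\zeta=\partial_ir_k(y_\emptyset)$, so that $\partial\Phi/\partial\zeta=-\dot x_i$. By Step~1 and Lemma~\ref{noid}, $\dot\eta_k$ vanishes on no open interval. Hence the preimage of an open dense set under $\eta_k$, and so under any $\eta_w$, is open and dense. The chain rule and Step~1 give the claim.

{\it Step 3: the points $y_w$ are distinct.} Assume this for words of length at most $m$. Suppose that $y_{wk}=y_v$ on an open interval, where $|w|=m$, $|v|\le m+1$ and $v\ne wk$. Choose $t_0$ in this interval at which the points $y_u$, $|u|\le m$, are distinct, and at which $(\dot y_w)_i\ne0$ and $(\dot y_{wk})_l\ne0$ for some $i$ and $l$. Let $\Phi=(\dot y_{wk}-\dot y_v)_l$. Its active words have length at most $m$. The symbol $\zeta=\partial_ir_k(y_w)$ does not occur in $\dot y_v$, because $wk$ is not an initial segment of $v$. So
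$$
\frac{\partial\Phi}{\partial\zeta}=-(\dot y_w)_i\,f_l(Y_{wk}),
$$
which is nonzero at $t_0$. This contradicts Lemma~\ref{noid}.

{\it Step 4: $\Gamma_w\ne0$ on a dense set.} Assume this for $w$, and suppose that $\Gamma_{wk}=0$ on an open interval. Choose $t_0$ there at which the points $y_u$, $|u|\le|w|$, are distinct, and at which $(\Gamma_w)_{lj}\ne0$ and $(\dot y_{wk})_s\ne0$ for some $l,j,s$. Take $\Phi=(\Gamma_{wk})_{ls}$ and $\zeta=(B_k(Y_w))_{js}$. Then $\psi=(y_{wk})_s$, and $\partial\Phi/\partial\zeta=\dot\eta_{wk}(\Gamma_w)_{lj}$ is nonzero at $t_0$. This again contradicts Lemma~\ref{noid}.
\end{proof}

Let $\delta(t)$ be the {\bf radius of analyticity} of $x$ at $t$. This is the supremum of the numbers $\delta\in[0,t_+-t]$ for which $x$ extends holomorphically from $(t-\delta,t+\delta)$ to the disc $|z-t|<\delta$. So $x$ is analytic at $t$ exactly when $\delta(t)>0$, and $\delta(s)\ge\delta(t)-|s-t|$. The following estimate is the source of all our nonanalyticity results. We have not tried to optimize the constant.

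\begin{theorem}\label{radius}
For a typical equation, every bounded solution satisfies
$$
S(t)\le\frac{1200\rho}{\delta(t)}
$$
at every point $t$ at which it is analytic.
\end{theorem}

The idea is that a perturbation of frequency $\lambda$, placed at the point $y_w(t)$, makes $x$ oscillate near $t$ with frequency about $\lambda|\dot y_w(t)|$. The amplitude of this oscillation is at least $e^{-5\rho\lambda}$, up to powers of $\lambda$. A function that is bounded on a disc of radius $\delta$ cannot oscillate with such an amplitude unless the frequency is $O(\rho\lambda/\delta)$. We use the following form of the two-constants theorem.

\begin{lemma}\label{two}
Let $\varphi$ be holomorphic for $|z-t|<h$, where $t$ is real. Suppose that $|\varphi|\le Ae^\kappa$ in this disc, with $\kappa\ge1$, and that $|\varphi|\le A$ on its real diameter. Then
$$
|\varphi(z)|\le Ae^{2\kappa|z-t|/h},\qquad|\varphi'(t)|\le2eA\kappa/h.
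$$
\end{lemma}

\begin{proof}
Assume that $t=0$ and $h=1$. The function $g(z)=\frac2\pi|\arg\frac{1+z}{1-z}|$ is harmonic in each half disc, with boundary values $0$ on the diameter and $1$ on the arc. By the maximum principle, $\log|\varphi/A|\le\kappa g$. Also $g(z)\le\frac4\pi\arctan|z|\le2|z|$. This gives the first inequality. The second is Cauchy's estimate on the circle $|z|=1/(2\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{radius}]
Suppose that $F$ has the property in Theorem~\ref{gp}, and that the estimate fails for a bounded solution $x$ at $t_0$. Then $x$ is nonconstant. There are a word $w$, a component $\psi=(y_w)_i$ and a positive rational $\delta_0<\delta(t_0)$ with $\delta_0|\dot\psi(t_0)|>1200\rho$. Put $m=|w|$. Both inequalities persist if $t_0$ is moved slightly. So we may assume that the points $y_v(t_0)$ with $|v|\le m+2$ are distinct, and that some entry $c=(\Gamma_w)_{lj}$ is nonzero at $t_0$. Translate time so that $t_0=-\delta_0$.

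We can now choose an integer $L$, positive rationals $c_0,s_0,h$ and a probe with indices $i,j$, where
\begin{equation}\label{data}
\delta_0s_0>1200\rho,\qquad h\le\delta_0/4,\qquad q\ge\frac{2\pi}{s_0h},
\end{equation}
so that $(F,x)\in\Sol_L$ and the following conditions hold, with $J=[t_0-h,t_0+h]$.
\begin{itemize}
\item[(a)] The solution extends holomorphically from $(-2\delta_0,0)$ to the disc $|z-t_0|<\delta_0$, and is bounded by $L$ there.
\item[(b)] On $J$ we have $c_0\le|c|\le2c_0$ and $s_0\le|\dot\psi|\le2s_0$.
\item[(c)] On $J$ we have $|y_w-b|\le\beta$, and $|y_v-b|\ge4\beta$ for all $v\ne w$ with $|v|\le m+2$.
\end{itemize}
These conditions define a closed set $\B\subseteq\Sol_L$; for (a) we use Montel's theorem. There are countably many choices of the data. By Theorem~\ref{crit} it suffices to verify \eqref{gain} for each such $\B$, with $T=2\delta_0+(m+3)L$.

From now on $(F,x)$ and $(\wt F,\wt x)$ are any two pairs in $\B$ that satisfy \eqref{close}. We assume that $\|P\|>R/\sqrt n$, and derive a contradiction when $n$ is large in terms of the data and $\K$. Write $\lambda=qn$ and
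$$
\varphi=\wt x_l^{(m+2)}-x_l^{(m+2)}.
$$

{\it The oscillation on the real axis.} In \eqref{deriv}, the word $w$ occurs only in the factor $f(Y_w)$ of the term $\Gamma_wf(Y_w)$. The formulas \eqref{chain} contain no derivatives of $f$. So when \eqref{deriv} is differentiated, a derivative of $f$ at $Y_w$ can arise only by differentiating a symbol for $f$ at $Y_w$ that is already present. It follows that $x^{(m+2)}$ contains such derivatives only in the term $\Gamma_wDf(Y_w)\dot Y_w$. Likewise $x^{(m+3)}$ contains none of order above two, and contains those of order two only in the term $\Gamma_wD^2f(Y_w)[\dot Y_w,\dot Y_w]$. All words in these two expressions have length at most $m+2$. By (c) and \eqref{fine}, on $J$ we have
\begin{equation}\label{osc}
\varphi=c\,\dot\psi\,P'(\psi)+O(R),\qquad
\dot\varphi=c\,\dot\psi^2P''(\psi)+O(R+\|P'\|).
\end{equation}
By \eqref{bb}, $\|P'\|\ge\frac2\pi\sqrt n\,R$ and $\|P''\|\ge\frac2\pi\lambda\|P'\|$. Put $A=5c_0s_0\|P'\|$. For large $n$,
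\begin{equation}\label{upper}
A\ge R,\qquad|\varphi|\le A\ \mbox{ on }J.
\end{equation}
By (b) and \eqref{data}, the range of $\psi$ on $[t_0-h/2,t_0+h/2]$ covers a period of $P$. So $|P''(\psi(t_*))|=\|P''\|$ at some point $t_*$ of this interval. Since $\frac2\pi>\frac12$, \eqref{osc} gives, for large $n$,
\begin{equation}\label{lower}
|\dot\varphi(t_*)|\ge\frac12c_0s_0^2\lambda\|P'\|=\frac{As_0\lambda}{10}.
\end{equation}

{\it The constraint from analyticity.} By (a) and Cauchy's estimates, $\varphi$ is holomorphic in the disc $|z-t_*|<\delta_0/2$, with a bound there that does not depend on $n$. By \eqref{crude}, there is a fixed $p\ge1$ such that $|\varphi|\le n^pR$ on the real diameter for large $n$. Since $R\ge e^{-5\rho\lambda}$, we also have $|\varphi|\le n^pRe^{5\rho\lambda}$ in the disc. Lemma~\ref{two} gives
$$
|\varphi(z)|\le n^pR\exp\big(20\rho\lambda|z-t_*|/\delta_0\big).
$$
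Now pass to the smaller disc $|z-t_*|<h/2$, whose real diameter lies in $J$. By \eqref{upper}, for large $n$ we have $|\varphi|\le A$ on that diameter, and $|\varphi|\le Ae^\kappa$ in the disc, where $\kappa=11\rho\lambda h/\delta_0$. A second application of Lemma~\ref{two} gives
$$
|\dot\varphi(t_*)|\le\frac{44e\,A\rho\lambda}{\delta_0}<\frac{120A\rho\lambda}{\delta_0}.
$$
With \eqref{lower} this yields $\delta_0s_0<1200\rho$, contrary to \eqref{data}.
\end{proof}

\begin{remark}
Suppose that $x$ is nonconstant and periodic. Let $t_0$ be a fixed point of some $\eta_w$, modulo the period, with $|\dot\eta_w(t_0)|>1$. Then \eqref{super} and Lemma~\ref{uc} give $S(t_0)=\infty$. So for a typical equation, every periodic solution is nonanalytic at all of its expansive periodic points. This is the counterpart, for the nonlinear systems \eqref{eq}, of the expectation in~\cite{mn} that $w_\infty\ne0$ generically.
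\end{remark}

\section{Bounded Solutions of Typical Equations: Nonanalyticity}

We come to the two main results.

\begin{theorem}\label{main}
Let $M\ge2$ and $N\ge1$. For a typical equation \eqref{eq}, every bounded solution $x$ satisfies one of the following.
\begin{itemize}
\item[(1)] The solution tends to an equilibrium as $t\to-\infty$, and it is analytic on $(-\infty,t_+)$.
\item[(2)] The solution has no limit as $t\to-\infty$, and for every $t<t_+$ and every $k$ it fails to be analytic at some point of $[t-r_k(x(t)),t]$.
\end{itemize}
In particular, every analytic recurrent solution is constant.
\end{theorem}

\begin{theorem}\label{one}
Let $M=1$ and $N\ge1$, and write $\eta=\eta_1$. A typical equation has the following property. Suppose that a bounded solution $x$ is analytic at all points of some interval $[\eta(t_0),t_0]$, and let $\hat x\in\alpha(x)$ be nonconstant and recurrent. Then $\hat S$ is positive and locally integrable, and there is a constant $\tau>0$ such that
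\begin{equation}\label{thr2}
\int_{t-r(\hat x(t))}^t\hat S(s)\,ds=\tau\qquad\mbox{for all }t\in\R.
\end{equation}
Thus the change of time $t\mapsto\int_0^t\hat S$ conjugates $\hat\eta$ to the translation by $-\tau$. If $\hat x$ is periodic, then the circle map induced by $\hat\eta$ is conjugate to an irrational rotation.
\end{theorem}

If $x$ itself is nonconstant and recurrent, one may take $\hat x=x$. Theorem~\ref{one} also applies on unstable manifolds. For example, suppose that the time-shift of a nonconstant periodic solution is not monotone, or has a periodic point on the circle. Then no solution that tends to this orbit as $t\to-\infty$ is analytic.

Both theorems rest on the following monotonicity property, which holds for every equation.

\begin{lemma}\label{mono}
Let $x$ be a bounded solution, and suppose that $S$ is integrable over $[\eta_l(t_0),t_0]$ for some $l$ and $t_0$. Then $S$ is locally integrable on $(-\infty,t_0]$, and for every $k$ the function
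$$
\tau_k(t)=\int_{\eta_k(t)}^tS(s)\,ds
$$
is nondecreasing on $(-\infty,t_0]$. In particular it has a finite limit $\tau_k(-\infty)$.
\end{lemma}

\begin{proof}
For a compact interval $J$, the change of variables inequality and \eqref{super} give
\begin{equation}\label{contr}
\int_{\eta_k(J)}S\le\int_JS(\eta_k(t))\,|\dot\eta_k(t)|\,dt\le\int_JS.
\end{equation}
The image of $[\eta_l(t_0),t_0]$ under the $n$th iterate of $\eta_l$ contains $[\eta_l^{n+1}(t_0),\eta_l^n(t_0)]$, and $\eta_l^n(t_0)\to-\infty$. So $S$ is locally integrable on $(-\infty,t_0]$.

Let $s<t\le t_0$. The interval with endpoints $\eta_k(s)$ and $\eta_k(t)$ lies in $\eta_k([s,t])$. Hence, by \eqref{contr},
\[
\tau_k(t)-\tau_k(s)=\int_s^tS-\int_{\eta_k(s)}^{\eta_k(t)}S\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $F$ have the properties in Lemma~\ref{hyp} and Theorems~\ref{gp} and~\ref{radius}. If $x(t)$ has a limit as $t\to-\infty$, then the limit is an equilibrium and is hyperbolic. In this case (1) holds by Theorem~\ref{suff}.

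It remains to show that $x$ has a limit if it is analytic at all points of some interval $[\eta_l(t_0),t_0]$. The radius $\delta(t)$ has a positive lower bound on this interval. So $S$ is bounded there by Theorem~\ref{radius}, and Lemma~\ref{mono} applies. Put $\sigma(t)=\int_{t_0}^tS$ for $t\le t_0$. Then $\sigma(\eta_k(t))=\sigma(t)-\tau_k(t)$, and therefore
$$
\sigma(\eta_{12}(t))-\sigma(\eta_{21}(t))=\big(\tau_1(\eta_2(t))-\tau_1(t)\big)+\big(\tau_2(t)-\tau_2(\eta_1(t))\big).
$$
The right-hand side tends to zero as $t\to-\infty$. Since $|\dot x|\le S$, we have $|x(s)-x(t)|\le|\sigma(s)-\sigma(t)|$. Thus $y_{12}(t)-y_{21}(t)\to0$ as $t\to-\infty$.

It follows that every $\hat x\in\alpha(x)$ satisfies $\hat y_{12}=\hat y_{21}$ identically. By Theorem~\ref{gp}, every such $\hat x$ is constant. So the accumulation points of $x(t)$ as $t\to-\infty$ are equilibria. They form a nonempty connected set, and equilibria are isolated. Hence $x(t)$ converges.
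\end{proof}

\begin{proof}[Proof of Theorem~\ref{one}]
As in the previous proof, Lemma~\ref{mono} applies to $x$. By \eqref{lsc} and Fatou's lemma,
$$
\hat\tau_1(t)\le\tau_1(-\infty)<\infty\qquad\mbox{for all }t\in\R.
$$
So Lemma~\ref{mono} applies to $\hat x$ with any $t_0$, and $\hat\tau_1$ is nondecreasing on $\R$. Since $\hat x\in\alpha(\hat x)$, the same use of Fatou's lemma gives $\hat\tau_1(t)\le\hat\tau_1(-\infty)$. Hence $\hat\tau_1$ is a constant $\tau$. By Lemma~\ref{uc}, $\hat S$ is positive. So $\tau>0$, the function $\sigma(t)=\int_0^t\hat S$ is strictly increasing, and $\sigma\circ\hat\eta=\sigma-\tau$.

If $\hat x$ has period $p$, then so does $\hat S$. In that case $\sigma$ conjugates $\hat\eta$ on $\R/p\mathbf Z$ to a rotation. If this rotation were rational, some iterate would satisfy $\hat x\circ\hat\eta^n=\hat x$ identically, with $n\ge1$. Theorem~\ref{gp} excludes this.
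\end{proof}

\begin{remark}
Points of analyticity and of nonanalyticity coexist for typical equations in a nonempty open subset of $\X$. Take $N=2$ and any $M\ge1$. Let $f$ depend only on $u_0$, so that \eqref{eq} reads
$$
\dot x=(-x_2,x_1)+(1-x_1^2-x_2^2)x,\qquad\mbox{and let}\qquad r_k(x)=2\pi k+\tfrac12x_1.
$$
The hyperbolic cycle $(\cos t,\sin t)$ persists for all nearby $F\in\X$, and after scaling the period to $1$ it varies continuously in $C^1$. This follows from the implicit function theorem with a phase condition, because the scaled equation defines a map from $C^1\times(0,\infty)$ to $C^0$ which is continuously differentiable in the solution and the period. Along the unperturbed cycle, each $\eta_k$ has the fixed point $-\pi/2$ modulo $2\pi$, with derivative $\frac12$. So for nearby equations the periodic solution is analytic on an open set, by Theorem~\ref{suff}(2). For typical nearby equations it is not analytic everywhere, by Theorem~\ref{main} or Theorem~\ref{one}.

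In this example $\frac14<\dot\eta_k<\frac74$, and these bounds can be brought arbitrarily close to $1$ by reducing the coefficient $\frac12$. So even for $M=1$, positive upper and lower bounds on $\dot\eta$, of the kind imposed in~\cite{hu}, do not by themselves imply analyticity.
\end{remark}

\section{Nowhere Analytic Solutions}

In the last example all the time-shifts contract a common interval. If instead some composition expands at each time, analyticity is lost everywhere. We give two situations in which this can be read off from the equation.

\begin{theorem}\label{nowhere}
Let $N=1$ and $M\ge2$. A typical equation has the following property. Let $x$ be a bounded solution such that $r_1'r_2'<0$ on the closure of its range. Then either $x$ tends to an equilibrium as $t\to-\infty$ and is analytic everywhere, or $x$ is nowhere analytic.
\end{theorem}

\begin{proof}
By Theorems~\ref{radius} and~\ref{main}, it suffices to show that $S$ is identically infinite if $x$ has no limit at $-\infty$. As at the end of the proof of Theorem~\ref{main}, there is then a nonconstant $\hat x=\lim x(\cdot+t_n)$ in $\alpha(x)$. Along both $x$ and $\hat x$ we have $\dot\eta_k=1-r_k'(x)\dot x$. So $\max\{\dot\eta_1,\dot\eta_2\}\ge1$, with strict inequality where the derivative of the solution is nonzero.

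Let $L$ bound the delays along $x$. By Lemma~\ref{uc}, for each $s\in[-L,0]$ there is a word $v$ such that $\hat y_v$ has nonzero derivative at $s$, and such that $\hat\eta_{v1}$ or $\hat\eta_{v2}$ has derivative greater than $1$ at $s$. By compactness, finitely many words suffice for all $s$. Hence there is $c>0$ such that, for all large $n$ and all $t\in[t_n-L,t_n]$,
$$
S(t)\ge c,\qquad\dot\eta_u(t)\ge1+c\ \mbox{ for some word }u.
$$
Let $S_0$ be the infimum of $S$ over $(-\infty,t_+)$. By \eqref{super}, we have $S\ge\max\{c,(1+c)S_0\}$ on these intervals.

Start at any time, and repeatedly apply whichever of $\eta_1$ and $\eta_2$ has derivative at least $1$ at the current point. This gives a sequence tending to $-\infty$ with steps of length at most $L$. It therefore meets $[t_n-L,t_n]$ for all large $n$. By \eqref{super}, $S$ does not increase along the sequence. Thus $S_0\ge\max\{c,(1+c)S_0\}$, and so $S_0=\infty$.
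\end{proof}

\begin{remark}
The second alternative occurs for typical equations in a nonempty open set. Start with a scalar equation with constant delays that has a hyperbolic periodic orbit. Wright's equation just beyond its first Hopf bifurcation will do~\cite{cmp}, with $f$ independent of $u_2,\ldots,u_M$. Add $\eps x$ to $r_1$ and $-\eps x$ to $r_2$. For small $\eps>0$ the orbit persists, as in the previous remark, in a whole neighborhood of the resulting equation.
\end{remark}

The next result applies to the small periodic orbits created in a Hopf bifurcation. It holds for systems and needs no sign condition.

\begin{theorem}\label{hopf}
Let $M\ge2$, and let $x_*$ be an equilibrium of $F_*\in\X$ with all $r_k(x_*)>0$. Assume that the only real zeros of $\det H(x_*,\cdot)$ are two simple zeros $\pm\omega$, and let $\xi\ne0$ satisfy $H(x_*,\omega)\xi=0$. Put $z_k=e^{-\ii\omega r_k(x_*)}$ and $c_k=Dr_k(x_*)\xi$, and assume that
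\begin{equation}\label{nonres}
z_1\ne\pm1,\qquad c_1(1-z_2)\ne c_2(1-z_1).
\end{equation}
Then for each $p_0>0$ there are neighborhoods $\mathcal U$ of $F_*$ and $W$ of $x_*$ with the following property. For a typical equation in $\mathcal U$, every nonconstant periodic solution with values in $W$ and period at most $p_0$ is nowhere analytic.
\end{theorem}

\begin{proof}
By Theorem~\ref{radius}, it suffices to find neighborhoods in which every such solution has $S$ identically infinite. Suppose that there are none. Then there are equations $F_n\to F_*$ with nonconstant periodic solutions $x_n\to x_*$, of period at most $p_0$, for which $S$ is finite somewhere. For each of them $S$ attains its minimum, which is finite and positive. Translate time so that this happens at $t=0$. By \eqref{super}, the time-shifts $\eta_{n,w}$ of $x_n$ satisfy
\begin{equation}\label{noexp}
\dot\eta_{n,w}(0)\le1\qquad\mbox{for all }w.
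\end{equation}

Let $\ell_n=\max|\dot x_n|$, which tends to zero. The functions $g_n=\dot x_n/\ell_n$ satisfy the differentiated equation
$$
\dot g_n=B_0g_n+\sum_{k=1}^M\dot\eta_{n,k}B_k\,g_n\circ\eta_{n,k},
$$
with the matrices of $F_n$ evaluated along $x_n$. So a subsequence converges locally uniformly to a bounded solution of the linearized equation at $x_*$. The limit is nonzero because the periods are bounded. By the spectral hypothesis it equals $\re(\theta e^{\ii\omega t}\xi)$ for some complex $\theta\ne0$. From \eqref{chain} we obtain
$$
\frac{1-\dot\eta_{n,w}(0)}{\ell_n}\to\re(\theta c_w),\qquad\mbox{where}\quad c_\emptyset=0,\quad c_{kw}=c_k+z_kc_w.
$$
By \eqref{noexp}, the set $E$ of all the numbers $c_w$ lies in the half plane $\re(\theta z)\ge0$. Each isometry $T_k(z)=c_k+z_kz$ maps $E$ into itself.

Applying the powers of $T_1$, we see that $\re(\theta z_1^mz)$ is bounded below on $E$ for each $m\ge0$. As $z_1\ne\pm1$, the origin is interior to the convex hull of finitely many of the numbers $z_1^m$. So $E$ is bounded. Let $D$ be the unique smallest closed disc containing $E$. Then $T_k(D)$ is the smallest closed disc containing $T_k(E)$. But $D$ also contains $T_k(E)$ and has the same radius, so $T_k(D)=D$. The center $z_0$ of $D$ therefore satisfies $c_k=(1-z_k)z_0$ for all $k$. This contradicts \eqref{nonres}.
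\end{proof}

For a scalar equation with $r_1'(x_*)=r_2'(x_*)\ne0$, the second condition in \eqref{nonres} reduces to $z_1\ne z_2$.

\section{Open Questions}

Our method needs infinitely many parameters, so it says nothing about a prescribed finite-dimensional family. A natural test case is the equation
$$
\dot x(t)=-\gamma x(t)-\kappa_1x(t-a_1-c_1x(t))-\kappa_2x(t-a_2-c_2x(t))
$$
of~\cite{berg,chk}. Does the conclusion of Theorem~\ref{main} hold for almost all values of its parameters? An intermediate problem is to fix $f$ and vary only the delay functions.

Theorem~\ref{main} decides whether a bounded solution is analytic, but in general it does not locate the points of nonanalyticity. For a typical equation, local boundedness of $S$ is necessary for analyticity at a point, and uniform contraction is sufficient. We do not know whether the necessary condition is typically also sufficient when $M\ge2$.

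For one delay, one would like to know when \eqref{thr2} implies analyticity. The case of a prescribed delay~\cite[Section~3]{mn} suggests that small divisors enter. We also do not know whether a typical equation with one delay can have an analytic recurrent solution that is not quasiperiodic.

\end{document}
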